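# Uniqueness for the Hermitian Monge–Ampère equation holds exactly in dimensions one and two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle the uniqueness problem for $(\omega+dd^cu)^n=f\omega^n$ with $0\le f\in L^p$, $p>1$, on compact Hermitian manifolds. On every surface, solutions are unique up to a constant, and Kołodziej's stability estimate holds with no lower bound on $f$. On every compact complex manifold of dimension at least three, uniqueness fails for some Hermitian metric and some smooth, almost everywhere positive density. In all dimensions, the solution set is isometric to a finite-dimensional convex set.

## 1. Introduction

Let $X$ be a compact connected complex manifold of dimension $n$ with a Hermitian metric $\omega$. Write $dd^c=i\partial\bar\partial$ and $\omega_u=\omega+dd^cu$. Let $\mathcal P$ be the set of bounded $\omega$-plurisubharmonic functions. Lebesgue norms are taken with respect to $\omega^n$. For $0\le f\in L^p$, $p>1$, put
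$$\mathcal S(\omega,f)=\{u\in\mathcal P:\ \omega_u^n=f\omega^n\}.$$
If $f\not\equiv0$, this set is nonempty after $f$ is multiplied by a suitable constant. This is due to Tosatti–Weinkove [TW] for smooth positive $f$ and to Kołodziej–Nguyen [KN1] in general. The uniqueness problem asks whether any two solutions differ by a constant.

### Previous results

For Kähler $\omega$, Kołodziej [Ko] proved uniqueness together with a stability estimate. Błocki [Bł] and Dinew [Di] extended uniqueness to more general measures.

Nie [Nie] used stability to prove regularity of weak solutions on Hermitian manifolds for which $\int_X\omega_u^n$ is independent of $u$. In her Remark 4.1 she raised the question of extending Kołodziej's stability theorem to all Hermitian manifolds.

Kołodziej–Nguyen [KN2] proved uniqueness and stability for every $\omega$ **when $f\ge c_0>0$**. This removed Nie's hypothesis from her regularity theorem; see [BLZ] for further regularity results. Lu–Phung–Tô [LPT] improved the estimate to $\operatorname{osc}(u-v)\le C\|f-g\|_p^{1/n}$, with $C$ still depending on $c_0$. Uniqueness is also known for certain closed reference forms [LWZ]. For general $\omega$ and densities that may vanish, the problem has remained open; see [LP, §4] and the introduction of [Li].

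### New results

**Theorem A.** *Let $(X,\omega)$ be a compact Hermitian surface, $p>1$ and $B>0$. There is $C=C(X,\omega,p,B)$ such that, if $u\in\mathcal S(\omega,f)$, $v\in\mathcal S(\omega,g)$ and $\|f\|_p,\|g\|_p\le B$, then*
$$\operatorname{osc}_X(u-v)\le C\|\sqrt f-\sqrt g\|_{2p}\le C\|f-g\|_p^{1/2}.$$
*In particular, solutions are unique up to a constant.*

**Theorem B.** *Let $n\ge3$.*

1. *On $\mathbb P^n$ there are a Hermitian metric $\omega$ and a smooth $f\ge0$, vanishing exactly on two smooth real hypersurfaces, such that $\mathcal S(\omega,f)$ contains a one-parameter family of smooth functions, no two of which differ by a constant.*
2. *Let $X$ be any compact complex $n$-manifold and let $q\ge2$ be an integer. There are a Hermitian metric $\omega$ and a smooth, almost everywhere positive $f$ such that $\mathcal S(\omega,f)/\mathbb R$ has dimension at least $q-1$.*

The equation is linear when $n=1$. Hence **uniqueness holds for all Hermitian metrics and all $L^p$ densities on $X$ if and only if $\dim X\le2$.**

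The next theorem describes the solution set in general, and gives meaning to the dimension in Theorem B.

**Theorem C.** *Let $n$ be arbitrary, $0\le f\in L^p$, $\mu=f\omega^n$ and $u_0\in\mathcal S(\omega,f)$. There are Borel sets $A_1,\dots,A_k$ of positive $\mu$-measure, with $1\le k\le C(X,\omega,p)\|f\|_p^p$, with the following properties. For each solution $u$, the function $u-u_0$ equals a constant $\ell_i(u)$ $\mu$-a.e. on $A_i$. The map $\ell=(\ell_1,\dots,\ell_k)$ is an isometry, for the sup norms, of $\mathcal S(\omega,f)$ onto a closed convex subset of $\mathbb R^k$.*

*Solutions are unique up to a constant in each of the following cases.*

1. *There is a Kähler metric $\omega_0$ with $\omega_0\le\omega\le\Lambda\omega_0$ and $\Lambda^n<2$.*
2. *There is a connected open set $\Omega$ such that $f=0$ a.e. outside $\Omega$ and $f$ is locally bounded below on $\Omega$ by positive constants.*

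Theorem B(1) shows that connectedness cannot be dropped in case 2.

### Known results used

Fix $p>1$. We use basic Bedford–Taylor theory (see [DK] for the Hermitian setting) and the following facts.

**(T1) Existence.** If $f>0$ is smooth, there are a unique $c>0$ and a smooth $u$, unique up to a constant, with $\omega_u>0$ and $\omega_u^n=cf\omega^n$ [TW]. If $0\le f\in L^p$ and $f\not\equiv0$, then $\mathcal S(\omega,cf)\ne\emptyset$ for some $c>0$ [KN1], and $\omega_u^n=e^uf\omega^n$ has a solution in $\mathcal P$ [Ng]. All these bounded solutions are Hölder continuous [LPT].

**(T2) Uniform bounds.** If $u\in\mathcal S(\omega,f)$ and $\|f\|_p\le B$, then $\operatorname{osc}u\le C$ [DK, KN1] and $\int f\omega^n\ge1/C$ [KN2, Prop. 2.4], where $C=C(X,\omega,p,B)$.

**(T3) Subsolutions** [GL, §2.1]. There are $m_p,M_p>0$ such that for every $g\ge0$ with $\|g\|_p\le1$ there is $\psi\in\mathcal P$ with $\omega_\psi^n\ge m_p\,g\,\omega^n$ and $\operatorname{osc}\psi\le M_p$.

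**(T4) Domination** [GL, §1.2]. If $u,v\in\mathcal P$ and $\omega_u^n\le c\,\omega_v^n$ on $\{u<v\}$ for some $c<1$, then $u\ge v$. In particular, $\omega_u^n\le c\,\omega_v^n$ on $X$ forces $c\ge1$.

**(T5) Mixed inequality** [Ng, Lemma 1.9]. If $u,v\in\mathcal P$ satisfy $\omega_u^n\ge f\omega^n$ and $\omega_v^n\ge g\omega^n$, then $\omega_u^j\wedge\omega_v^{n-j}\ge f^{j/n}g^{1-j/n}\omega^n$.

**(T6) Approximation** [LPT, §3.1]. Let $u\in\mathcal S(\omega,f)$, and let smooth $f_j>0$ converge to $f$ in $L^p$. There are smooth $u_j\to u$ uniformly with $\omega_{u_j}>0$ and $\omega_{u_j}^n=e^{\varepsilon_j}f_j\omega^n$, where the functions $\varepsilon_j$ tend to $0$ uniformly.

## 2. Smooth non-uniqueness on projective space

We prove Theorem B(1) by a direct computation.

Write $n=a+b+1$ with $a,b\ge1$, and use homogeneous coordinates $[z:w]$ with $z\in\mathbb C^{a+1}$, $w\in\mathbb C^{b+1}$. On $\{z\ne0,\ w\ne0\}$ put
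$$t=\log\frac{|z|^2}{|w|^2},\qquad \alpha=dd^c\log|z|^2,\qquad\beta=dd^c\log|w|^2,\qquad\gamma=i\partial t\wedge\bar\partial t.$$
The forms $\alpha,\beta,\gamma$ are semipositive of ranks $a,b,1$. The Fubini–Study form is $x\alpha+(1-x)\beta+x(1-x)\gamma$, where $x=e^t/(1+e^t)$. Thus $A\alpha+B\beta+C\gamma$ is positive when $A,B,C>0$, and its $n$-th power is $A^aB^bC$ times a fixed volume form. Also,
$$dd^ch(t)=h'(\alpha-\beta)+h''\gamma .$$

Choose smooth functions $A,B,C$ of $t$ that are positive for $|t|>1$, equal the Fubini–Study coefficients for $|t|\ge2$, and satisfy
$$A=(1-t)^2,\qquad B=(1+t)^2,\qquad C=1\qquad\text{for }|t|\le3/2.$$
Then $\theta=A\alpha+B\beta+C\gamma$ extends to a smooth semipositive form on $\mathbb P^n$. It is degenerate exactly on $\{t=\pm1\}$.

Choose a smooth $\phi(t)$ with $\phi'$ compactly supported, $\phi'(-1)=1$ and $\phi'(1)=-1$. For small $\varepsilon>0$,
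$$\omega:=\theta-\varepsilon\,dd^c\phi=(A-\varepsilon\phi')\alpha+(B+\varepsilon\phi')\beta+(C-\varepsilon\phi'')\gamma$$
is a Hermitian metric. Set $f=\theta^n/\omega^n$.

We look for solutions $u=\varepsilon\phi+h(t)$ with $P=h'$ supported in $[-1,1]$. The equation becomes
$$(A+P)^a(B-P)^b(1+P')=A^aB^b\qquad\text{on }(-1,1).$$
Taylor's formula gives functions $R_1,R_2,R_3$, smooth near $0\in\mathbb R^2$, with
$$(1+\xi)^{-a}(1-\eta)^{-b}-1=-a\xi+b\eta+\xi^2R_1+\xi\eta R_2+\eta^2R_3 .$$
The function $E(t)=\exp\left(-\frac a{1-t}-\frac b{1+t}\right)$ on $(-1,1)$ satisfies $E'=(-a/A+b/B)E$. Substituting $P=Ey$, the equation becomes
$$y'=y^2\Big(\frac E{A^2}R_1+\frac E{AB}R_2+\frac E{B^2}R_3\Big),\qquad R_i=R_i\Big(\frac{Ey}A,\frac{Ey}B\Big).$$
Since $E$ vanishes to infinite order at $\pm1$, the right side is smooth on $[-1,1]\times(-\delta,\delta)$ for some $\delta>0$. It vanishes at $y=0$. So for small $s$ there is a small smooth solution $y_s$ on $[-1,1]$ with $y_s(0)=s$.

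Extended by zero, $P_s=Ey_s$ is smooth on $\mathbb R$. For small $s$ we have $|P_s|\le\frac12\min(A,B)$ and $C+P_s'>0$. Hence
$$u_s=\varepsilon\phi(t)+\int_{-\infty}^tP_s$$
is a smooth $\omega$-plurisubharmonic function on $\mathbb P^n$ with $\omega_{u_s}^n=f\omega^n$. Since $P_s(0)=sE(0)$, no two of these functions differ by a constant. ∎

Applying (T6) to $u_0$ and $u_s$ with $f_j=f+1/j$ shows that stability fails as well. There are pairs of uniformly bounded smooth positive densities whose difference tends to zero uniformly, while their solutions stay a fixed distance apart modulo constants.

## 3. Surfaces

In this section $n=2$, and constants $C$ depend only on $X,\omega,p,B$. Fix a Gauduchon metric $\eta$, so that $dd^c\eta=0$ [Ga]. Theorem A follows from a uniform linear estimate.

**Proposition 3.1.** *Let $T=\omega_\varphi>0$ be smooth, with $T^2=f\omega^2$ and $\|f\|_p\le B$. If $w,h$ are smooth, $a\in\mathbb R$, and*
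$$dd^cw\wedge T=aT^2+h\sqrt f\,\omega^2,$$
*then $\operatorname{osc}w\le C\|h\|_{2p}$.*

For Kähler metrics, estimates of this type go back to [GPS]. Our proof uses the Hodge index theorem for $dd^c$-closed forms [Bu] to verify Doeblin's contraction condition for a resolvent.

*Proof.* Put $Lw=dd^cw\wedge T/T^2$ and $P=\kappa(\kappa-L)^{-1}$, where $\kappa\in(0,1]$ will be chosen in Step 3. Until then, constants are independent of $\kappa$. By the maximum principle, $P$ preserves nonnegativity, and $P1=1$. Its adjoint $Q$ therefore preserves smooth probability measures. If $\nu$ is such a measure and $Q\nu=GT^2$, the adjoint equation reads
$$dd^c(GT)=\kappa(Q\nu-\nu).\tag{3.1}$$

**Step 1: $Q$ improves integrability.** For $\psi\in\mathcal P$, (3.1) and (T2) give
$$\int GT\wedge\omega_\psi=1+\kappa\int(\psi-\varphi)(Q\nu-\nu)\le C+\operatorname{osc}\psi.\tag{3.2}$$
Let $p_1=(1+p)/2$. Given a function $\chi$ with $\|\chi\|_{2p_1}\le1$, take $\psi$ from (T3) for the density $\chi^2$ and the exponent $p_1$. By (T5), $T\wedge\omega_\psi\ge\sqrt{m_{p_1}f}\,|\chi|\,\omega^2$. So for all $\chi$,
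$$\int G\sqrt f\,|\chi|\,\omega^2\le C\|\chi\|_{2p_1}.\tag{3.3}$$
Define $s$ by $1/s=1/(2p_1)-1/(2p)$, and let $r>1$ be its conjugate exponent. Since $\|\sqrt f\chi\|_{2p_1}\le C\|\chi\|_s$, (3.3) and duality give
$$\|Q\nu/\omega^2\|_r=\|Gf\|_r\le C.\tag{3.4}$$

**Step 2: correction to $dd^c$-closed forms.** Let $\nu_1,\nu_2$ be smooth probability measures and write $Q^2\nu_i=G_iT^2$. By (3.1) and (3.4),
$$dd^c(G_iT)=\kappa b_i\omega^2,\qquad\int b_i\omega^2=0,\qquad\|b_i\|_r\le C.$$
The fixed elliptic operator $e\mapsto dd^c(e\omega)/\omega^2$ is adjoint to $w\mapsto dd^cw\wedge\omega/\omega^2$, whose kernel consists of the constants. Its generalized inverse has order $-2$ on a real four-manifold, so its integral kernel is $O(d(x,y)^{-2})$. Thus there are smooth $e_i$ with
$$dd^c(e_i\omega)=b_i\omega^2,\qquad|e_i(x)|\le C\int d(x,y)^{-2}|b_i(y)|\,\omega^2(y).$$
Let $\sigma_j$ be the positive measure $G_jT\wedge\omega$. Its mass is at most $C$ by (3.2). We claim that
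$$\int|e_i|\,d\sigma_j\le C\qquad(i,j=1,2).\tag{3.5}$$

Take coordinates $z$ centered at a point $y$, obtained by translation from a fixed finite atlas, and a fixed cutoff $\chi$ equal to $1$ near $0$. For a fixed small $\varepsilon$ and all small $\tau>0$, the function $\psi=\varepsilon\chi(z)\log(|z|^2+\tau^2)$ is $\omega$-plurisubharmonic. It satisfies $\|\psi\|_s\le C$, and $\omega_\psi\ge C^{-1}\tau^{-2}\omega$ on $\{|z|\le\tau\}$. Moreover,
$$\int G_jT\wedge\omega_\psi=\sigma_j(X)+\kappa\int\psi\, b_j\,\omega^2\le C.$$
Therefore $\sigma_j(B(y,\tau))\le C\tau^2$ for all $y$ and $\tau$.

For $l\ge0$, the function $y\mapsto4^l\sigma_j(B(y,2^{-l}))$ is thus bounded by $C$. By Fubini its integral is at most $C4^{-l}$, so its $L^s$ norm is at most $C4^{-l/s}$. Summing over $l$ shows that $\Phi_j(y)=\int d(x,y)^{-2}d\sigma_j(x)$ satisfies $\|\Phi_j\|_s\le C$. Hence $\int|e_i|\,d\sigma_j\le C\|b_i\|_r\|\Phi_j\|_s\le C$, which is (3.5).

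**Step 3: the Hodge index argument.** The forms $\gamma_i=G_iT-\kappa e_i\omega$ are $dd^c$-closed. Choose real $a_1,a_2$ with $|a_1|+|a_2|=1$ such that $\gamma=a_1\gamma_1+a_2\gamma_2$ satisfies $\int\gamma\wedge\eta=0$.

Because $\eta$ is Gauduchon, we can solve $(\gamma+dd^c\phi)\wedge\eta=0$. A trace-free real $(1,1)$-form on a surface has nonpositive square. So by Stokes' theorem,
$$\int\gamma^2=\int(\gamma+dd^c\phi)^2\le0.$$
Put $G=a_1G_1+a_2G_2$ and $e=a_1e_1+a_2e_2$. Expanding $\gamma^2$ and using (3.5),
$$\int G^2T^2\le2\kappa\int e\,GT\wedge\omega-\kappa^2\int e^2\omega^2\le C\kappa .$$
Since $\int T^2\le C$, it follows that $|a_1+a_2|\le\int|G|T^2\le C\sqrt\kappa$. We may assume $|a_1|\ge1/2$. The identity $a_1(G_1-G_2)=G-(a_1+a_2)G_2$ then gives $\int|G_1-G_2|T^2\le C\sqrt\kappa$.

Now fix $\kappa$ so that this last bound is at most $1$. For every smooth $w$,
$$\int P^2w\,(\nu_1-\nu_2)=\int w\,(G_1-G_2)T^2\le\tfrac12\operatorname{osc}w.$$
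As $\nu_1,\nu_2$ are arbitrary, $\operatorname{osc}P^2w\le\frac12\operatorname{osc}w$.

**Step 4: conclusion.** The hypothesis says $Lw=a+H$ with $H=h/\sqrt f$. By (3.3), $|\int PH\,\nu|\le C\|h\|_{2p}$ for every $\nu$. Hence $\|PH\|_\infty\le C\|h\|_{2p}$. Also $Pw-w=\kappa^{-1}(a+PH)$, and $P$ does not increase oscillation. Therefore
$$\operatorname{osc}w\le\operatorname{osc}P^2w+2\operatorname{osc}(Pw-w)\le\tfrac12\operatorname{osc}w+C\|h\|_{2p}.\qquad∎$$

*Proof of Theorem A.* By (T6), after replacing $B$ by $B+1$, we may assume that $u,v,f,g$ are smooth and $f,g>0$.

For $t\in[0,1]$ define $\sqrt{f_t}=(1-t)\sqrt f+t\sqrt g$. Then $\|f_t\|_p\le B$. By (T1), solve
$$\omega_{u_t}^2=e^{2c_t}f_t\,\omega^2,\qquad\int u_t\,\omega^2=0.$$
The linearization $(w,a)\mapsto Lw-a$, with $\int w\,\omega^2=0$, is injective by the maximum principle and has index zero. By the implicit function theorem and uniqueness in (T1), $(u_t,c_t)$ is smooth in $t$. Up to constants, $u_0=u$ and $u_1=v$.

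The arithmetic–geometric mean inequality gives
$$e^{c_t}\int\sqrt{f_t}\,\omega^2\le C\int\omega_{u_t}\wedge\eta=C\int\omega\wedge\eta .$$
By (T2) and Hölder's inequality, $\int\sqrt f\,\omega^2$ and $\int\sqrt g\,\omega^2$ are at least $1/C$. So $e^{c_t}\le C$.

Differentiating in $t$, with $T=\omega_{u_t}$, we obtain
$$dd^c\dot u_t\wedge T=\dot c_t\,T^2+e^{c_t}(\sqrt g-\sqrt f)\sqrt{e^{2c_t}f_t}\;\omega^2 .$$
Proposition 3.1 gives $\operatorname{osc}\dot u_t\le C\|\sqrt f-\sqrt g\|_{2p}$. Integrating in $t$ proves the first inequality. The second follows from $|\sqrt f-\sqrt g|^2\le|f-g|$. ∎

## 4. The solution set in arbitrary dimension

Fix $0\le f\in L^p$ and put $\mu=f\omega^n$. Write $\mathcal S=\mathcal S(\omega,f)$ and $\mathcal S^+=\{v\in\mathcal P:\omega_v^n\ge\mu\}$. By (T5), $\mathcal S^+$ is convex.

Call a Borel set $A$ **critical** if there are no $\psi\in\mathcal P$ and $\lambda>1$ with $\omega_\psi^n\ge\lambda1_A\mu$. This notion is modeled on critical classes in ergodic control [AG] and on the Aubry set of weak KAM theory.

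**Lemma 4.1.** *Suppose $\psi\in\mathcal P$ satisfies $\omega_\psi^n\ge\lambda g\omega^n$, with $\lambda>1$ and $g\ge0$. There are $\lambda'>1$ and $\delta>0$ such that every $g'\ge0$ with $\|g'-g\|_p\le\delta$ admits $\psi'\in\mathcal P$ with $\omega_{\psi'}^n\ge\lambda'g'\omega^n$.*

*Proof.* Choose $s\in(0,1)$ with $\lambda'=(1-s)^n\lambda>1$, and put $\delta=s^nm_p/\lambda'$. Take $\rho$ from (T3) for the density $|g'-g|/\delta$. Then $\psi'=(1-s)\psi+s\rho$ satisfies $\omega_{\psi'}^n\ge\lambda'(g+|g'-g|)\omega^n$. ∎

**Lemma 4.2.**

(a) *If $A$ is critical, then $\|1_Af\|_p\ge m_p$, and some $u_A\in\mathcal P$ satisfies $\omega_{u_A}^n\le1_A\mu$.*

(b) *The intersection of a decreasing sequence of critical sets is critical.*

(c) *Let $u\in\mathcal P$ satisfy $\omega_u^n\le1_A\mu$, let $v\in\mathcal S^+$, and put $M=\sup_X(v-u)$. Then $A\cap\{v-u=M\}$ is critical.*

*Proof.* (a) The bound follows from (T3). By (T1) we can solve $\omega_{u_A}^n=c1_A\mu$, and criticality forces $c\le1$.

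(b) This follows from Lemma 4.1 and dominated convergence.

(c) By (b), it suffices to show that $A_\varepsilon=A\cap\{v-u>M-\varepsilon\}$ is critical for each $\varepsilon>0$. Suppose $\omega_\psi^n\ge\lambda1_{A_\varepsilon}\mu$ with $\lambda>1$. Choose $s>0$ so small that $v_s=(1-s)v+s\psi$ satisfies $|v_s-v|\le\varepsilon/4$. By (T5),
$$\omega_{v_s}^n\ge(1-s+s\lambda^{1/n})^n1_{A_\varepsilon}\mu .$$
The set $\{u+M-\varepsilon/2<v_s\}$ is contained in $\{v-u>M-\varepsilon\}$. On it we therefore have $\omega_u^n\le c\,\omega_{v_s}^n$ with $c<1$. By (T4), $v_s\le u+M-\varepsilon/2$. Hence $v-u\le M-\varepsilon/4$, a contradiction. ∎

### Proof of Theorem C

**The sets $A_i$.** Call a critical set *minimal* if all its critical subsets have the same $\mu$-measure.

Every critical set $E_1$ contains a minimal one. Indeed, choose successively a critical $E_{j+1}\subset E_j$ whose measure is within $1/j$ of the infimum over critical subsets of $E_j$. By Lemma 4.2(b) the intersection is critical, and it is minimal by construction. Also $X$ is critical, by Lemma 4.2(c) with $u=v=u_0$.

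Let $A_1,\dots,A_k$ be any maximal family of minimal critical sets with $\mu$-null pairwise intersections. By Lemma 4.2(a), $k\le(\|f\|_p/m_p)^p$.

For $v\in\mathcal S^+$, Lemma 4.2(c) and minimality show that $v-u_{A_i}$ is $\mu$-a.e. constant on $A_i$. The same holds for $u_0$. So $v-u_0$ equals a constant $\ell_i(v)$ $\mu$-a.e. on $A_i$. This defines an affine map $\ell:\mathcal S^+\to\mathbb R^k$.

**Isometry.** Let $u\in\mathcal S$ and $v\in\mathcal S^+$. By Lemma 4.2(c), the set where $v-u$ attains its supremum contains a minimal critical set. By maximality of the family, it meets some $A_i$ in positive measure. Thus
$$\sup_X(v-u)=\max_i\big(\ell_i(v)-\ell_i(u)\big).\tag{4.1}$$
So $\ell|_{\mathcal S}$ is an isometry. Its image is closed, because $\mathcal S$ is complete in the sup norm.

**Convexity.** It suffices to prove
$$\ell(\mathcal S)=\ell(\mathcal S^+).\tag{4.2}$$
Given $v_0\in\mathcal S^+$, use (T1) to solve successively $\omega_{v_{j+1}}^n=e^{v_{j+1}-v_j}\mu$. If $v_j\in\mathcal S^+$, then (T4), applied to $v_{j+1}$ and $v_j-\varepsilon$ for every $\varepsilon>0$, gives $v_{j+1}\ge v_j$. Hence $v_{j+1}\in\mathcal S^+$.

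On $A_i$ we have $\omega_{v_{j+1}}^n=e^{\ell_i(v_{j+1})-\ell_i(v_j)}\mu$. Criticality forces $\ell(v_{j+1})=\ell(v_j)$. By (4.1), the increasing sequence $v_j$ is bounded. It converges a.e. to some $u\in\mathcal P$. The Bedford–Taylor convergence theorem gives $\omega_u^n=\mu$, and $\ell(u)=\ell(v_0)$. This proves (4.2).

**Case 1.** Put $V=\int\omega_0^n$. By (T1) for $\omega_0$, there is a bounded $\omega_0$-plurisubharmonic $\psi$ with
$$\omega_\psi^n\ge(\omega_0+dd^c\psi)^n=\frac V{\mu(A_i)}1_{A_i}\mu .$$
Criticality gives $\mu(A_i)\ge V$. Therefore $kV\le\mu(X)\le\int(\Lambda\omega_0+dd^cu_0)^n=\Lambda^nV$. So $k=1$, which gives uniqueness.

**Case 2.** We use a logarithmic version of the collar argument of [KN2]. Let $u,v\in\mathcal S$, normalized so that $w=u-v$ has minimum $0$. By Lemma 4.2, $\mu(\{w=0\})>0$.

Fix a coordinate ball $D\Subset\Omega$. Apply (T6) to $u$ and $v$, with densities $f_j$ uniformly bounded below on $D$. For small $\varepsilon>0$ and large $j$, put
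$$h_j=\log(u_j-v_j+\varepsilon),\qquad R_j=\sum_{l=0}^{n-1}\omega_{u_j}^l\wedge\omega_{v_j}^{n-1-l}.$$
Stokes' theorem gives
$$\int i\partial h_j\wedge\bar\partial h_j\wedge R_j=\int\frac{\omega_{u_j}^n-\omega_{v_j}^n}{u_j-v_j+\varepsilon}-\int h_j\,dd^cR_j .$$
The first term on the right tends to $0$ as $j\to\infty$. Each term of $dd^cR_j$ is a fixed smooth form wedged with powers of $\omega_{u_j}$ and $\omega_{v_j}$. By the Chern–Levine–Nirenberg inequalities, $dd^cR_j$ has uniformly bounded total variation. So the left side is at most $C|\log\varepsilon|$ for large $j$.

Pointwise,
$$|\nabla h_j|_\omega^2\,\omega_{u_j}^n\le C(\operatorname{tr}_\omega\omega_{u_j})\;i\partial h_j\wedge\bar\partial h_j\wedge\omega_{u_j}^{n-1},$$
and $\operatorname{tr}_\omega\omega_{u_j}$ is bounded in $L^1$. By Cauchy–Schwarz, $\int_D|\nabla h_j|\,\omega^n\le C_D|\log\varepsilon|^{1/2}$.

Letting $j\to\infty$, we find that $\log(w+\varepsilon)/\log\varepsilon$ has total variation $O(|\log\varepsilon|^{-1/2})$ on $D$. As $\varepsilon\to0$, it converges boundedly to $1_{\{w=0\}}$. This indicator is therefore a.e. constant on $D$, and hence on the connected set $\Omega$. So $w=0$ $\mu$-a.e. Thus $\ell(u)=\ell(v)$ and $u=v$. ∎

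## 5. Non-uniqueness on every manifold of dimension at least three

Fix $X$ with $n\ge3$, a background Hermitian metric $\omega_0$, and $q\ge2$. We will construct $q$ disjoint compact sets with pseudoconcave boundaries, and then choose $\omega$ and $f$ so that each of them is critical. The indices $i=1,\dots,q$ are called *colors*.

Let
$$\Delta=\{z=(\zeta,w)\in\mathbb C\times\mathbb C^{n-1}:\ |\zeta|\le1,\ |w_a|\le2\text{ for all }a\}.$$
A *disc chart* is a biholomorphism $\Psi$ from a neighborhood of $\Delta$ onto an open subset of $X$. Its *center* is $\Psi(0)$, and its *end* is $\Psi(\Delta\cap\{|\zeta|=1\})$.

**Lemma 5.1.** *There are nonempty open sets $N_i\Subset N_i'$, with the $\overline{N_i'}$ pairwise disjoint, such that:*

- *some $\sigma\in C^\infty(X)$ is strictly plurisubharmonic near the closure of $N'=\bigcup_iN_i'$;*
- *each point of $\overline{N_i}$ is the center of a disc chart $\Psi$ with end in $N_i$ and with $\Psi(\Delta)\cap\overline{N_l'}=\emptyset$ for all $l\ne i$.*

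*Proof.* For each color, cover $X$ by finitely many coordinate polydiscs, with coordinates defined near their closures. The distinguished boundaries are totally real $n$-tori. Translate the polydiscs slightly, so that each color still covers $X$ and all the tori are pairwise transverse.

The set $Z$ of points lying on two or more tori is then finite. Let $M_i$ be the union of the tori of color $i$, with $Z$ removed. The $M_i$ are disjoint, and their union $M$ is a totally real submanifold.

Let $\mathbb D$ be the unit disc and put $b_c(\zeta)=(\zeta+c)/(1+\bar c\zeta)$. In a polydisc $\mathbb D^n$, for $y\in\mathbb D^n$ and $c=(c_2,\dots,c_n)\in\mathbb D^{n-1}$, define
$$g_{y,c}(\zeta)=\big(b_{y_1}(\zeta),\ b_{y_2}(\zeta b_{c_2}(\zeta)),\ \dots,\ b_{y_n}(\zeta b_{c_n}(\zeta))\big).$$
This is a holomorphic embedding near $\overline{\mathbb D}$, with $g_{y,c}(0)=y$ and with boundary on the torus. For fixed $y$, almost every $c$ has two properties:

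1. $g_{y,c}(\partial\mathbb D)$ misses $Z$;
2. $g_{y,c}(\mathbb D\setminus\{0\})$ misses all the tori.

For (1), hitting a given point determines $\zeta$ and then prescribes $b_{c_2}(\zeta)$, which is a nonconstant real-analytic function of $c_2$.

For (2), note that $|\partial_{\bar c}b_c(\zeta)|/|\partial_cb_c(\zeta)|=|\zeta b_c(\zeta)|<1$ when $\zeta,c\in\mathbb D$. Hence $(\zeta,c)\mapsto g_{y,c}(\zeta)$ is a local diffeomorphism on $(\mathbb D\setminus\{0\})\times\mathbb D^{n-1}$. The preimage of a torus has real dimension $n$. Since $n<2n-2$, its projection to $\mathbb D^{n-1}$ has measure zero.

By (1), continuity and compactness of $X$, there are compact sets $L_i\subset M_i$ with the following property. For each $x\in X$ there are a polydisc of color $i$, a neighborhood $V$ of $x$ in it, and a nonempty open $W\subset\mathbb D^{n-1}$, such that $g_{y,c}(\partial\mathbb D)\subset L_i$ for all $(y,c)\in V\times W$.

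If $x\in L_i$, choose $c\in W$ satisfying (2) for $y=x$. Then $g_{x,c}(\overline{\mathbb D})$ misses $\bigcup_{l\ne i}L_l$. For $y$ near $x$, the discs $g_{y,c}(\overline{\mathbb D})$ stay a fixed positive distance from this union. Now use compactness of $L_i$. For all small $\varepsilon$, each $y$ with $d(y,L_i)\le\varepsilon$ is the center of a disc $g_{y,c}$ with boundary in $L_i$ and at distance greater than $2\varepsilon$ from the other $L_l$.

Let $N_i$ and $N_i'$ be the $\varepsilon$- and $2\varepsilon$-neighborhoods of $L_i$. The required charts are $\Psi(\zeta,w)=g_{y,c}(\zeta)+(0,\delta w)$ with $\delta>0$ small. The squared distance to $M$ is smooth and strictly plurisubharmonic near $\bigcup L_i$. Cutting it off gives $\sigma$ when $\varepsilon$ is small. ∎

We next replace these discs by tubes that are thick near their centers and exponentially thin elsewhere.

**Lemma 5.2.** *There are finitely many disc charts $\Psi_j$, with colors $i(j)$, and polynomial maps $F_j:\mathbb C^n\to\mathbb C^{n-1}$ with the following properties. Put*
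$$\rho_j=|F_j|^2e^{-|z|^2},\qquad Q_j=\Psi_j(\Delta\cap\{\rho_j\le1\}),\qquad K_i=\bigcup_{i(j)=i}Q_j.$$

(a) *The compact sets $K_i$ are pairwise disjoint, and $N_i\subset K_i$.*

(b) *$Q_j\cap Q_{j'}\subset N'$ for $j\ne j'$.*

(c) *$Q_j\cap\Psi_j(\partial\Delta)\subset N_{i(j)}$.*

(d) *$d\rho_j\ne0$ on $\Delta\cap\{\rho_j=1\}$.*

*Proof.* For each chart of color $i$ from Lemma 5.1, choose $0<r<1/8$ with $\Psi(\{|z|_\infty\le8r\})\subset N_i'$. Select finitely many charts so that the *cores* $\Psi_j(\{|z|_\infty<r_j\})$ of color $i$ cover $\overline{N_i}$. There is $\delta>0$ such that this covering property, and all the inclusion and avoidance properties of the charts, persist when each $\Psi_j$ is replaced by $\Psi_j(\cdot+a_j)$ with $|a_j|\le\delta$.

For a large integer $m$, set
$$F_j(\zeta,w)=(2r_j)^{-m}\big(w_1^m-\zeta^m,\ \dots,\ w_{n-1}^m-\zeta^m\big).$$
Constants below are independent of $m$ and of the $a_j$. For large $m$ we have $\rho_j<1$ on $\{|z|_\infty\le r_j\}$, so $N_i\subset K_i$. By homogeneity, the radial derivative of $\rho_j$ is $2(m-|z|^2)\rho_j$, which gives (d).

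Suppose $z\in\Delta$ and $\rho_j(z)\le1$. Then $|w_a^m-\zeta^m|\le C(2r_j)^m$ for all $a$. There are two cases.

- If $|\zeta|\le4r_j$, then $|z|_\infty\le8r_j$ for large $m$. The corresponding point of $X$ lies in $N'_{i(j)}$.
- If $|\zeta|>4r_j$, then $|(w_a/\zeta)^m-1|\le C2^{-m}$. So $z$ is within $C2^{-m}$ of one of the $m^{n-1}$ flat discs $D_\lambda=\{(\zeta,\lambda\zeta):|\zeta|\le1\}$, where $\lambda_1^m=\dots=\lambda_{n-1}^m=1$.

In both cases $|w_a|<2$, which proves (c).

Put $\tau=2^{-m/2}$. We claim that for large $m$ the $a_j$ can be chosen so that
$$d\big(\Psi_j(D_\lambda+a_j),\ \Psi_{j'}(D_{\lambda'}+a_{j'})\big)>\tau\qquad\text{for all }j\ne j'\text{ and all }\lambda,\lambda'.\tag{5.1}$$
Choose a $\tau$-net of $O(\tau^{-2})$ points in each $D_\lambda$. If (5.1) fails, some net points $z,z'$ satisfy $d(\Psi_j(z+a_j),\Psi_{j'}(z'+a_{j'}))\le C\tau$. For fixed $z,z',a_{j'}$, this confines $a_j$ to a set of measure $O(\tau^{2n})$. The bad parameters therefore have total measure $O(m^{2n-2}\tau^{2n-4})$. This tends to $0$ because $n\ge3$, which proves the claim.

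Use these translated charts. Since $2^{-m}=o(\tau)$, a common point of $Q_j$ and $Q_{j'}$ must fall under the first case for one of the two indices, say $j$. It then lies in $N'_{i(j)}$, which proves (b). Since $Q_{j'}$ misses $N_l'$ for $l\ne i(j')$, we also get $i(j)=i(j')$. This proves (a). ∎

From now on we regard $F_j$ and $\rho_j$ as functions on the image of the $j$-th chart. Put $\Sigma_j=Q_j\cap\{\rho_j=1\}$ and $\Sigma=\bigcup_j\Sigma_j$. By (d), the compact set $\Sigma$ has measure zero. For a real $(1,1)$-form $\alpha$ and a $(1,0)$-vector $\xi$, write $\alpha[\xi]=-i\alpha(\xi,\bar\xi)$.

**Lemma 5.3.** *There are a smooth $(1,1)$-form $\theta\ge0$, positive outside $\Sigma$, and $\phi\in C^\infty(X)$ such that:*

(a) *$\omega:=\theta-dd^c\phi$ is a Hermitian metric;*

(b) *if $v$ is smooth and $\theta+dd^cv>0$, then every maximum point of $v|_{K_i}$ is an interior point of $K_i$.*

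*Proof.* In the $j$-th chart put
$$\alpha_a=dF_{j,a}-F_{j,a}\,\partial|z|^2,\qquad\theta_j=\sum_{a=1}^{n-1}i\,\alpha_a\wedge\bar\alpha_a .$$
The form $\theta_j$ is semipositive and has a nontrivial kernel at every point. Differentiation gives
$$\partial\rho_j=e^{-|z|^2}\sum_a\bar F_{j,a}\,\alpha_a,\qquad dd^c\rho_j=e^{-|z|^2}\theta_j-\rho_j\,dd^c|z|^2 .$$
Hence, at points of $\Sigma_j$,
$$\theta_j[\xi]=0\quad\Longrightarrow\quad\partial\rho_j(\xi)=0\ \text{ and }\ dd^c\rho_j[\xi]=-|\xi|^2.\tag{5.2}$$

Let $Y_j=\overline{N'}\cup\bigcup_{j'\ne j}\Sigma_{j'}$. By Lemma 5.2(b), this closed set is disjoint from $\Sigma_j\setminus\overline{N'}$. Choose a smooth $\chi_j\ge0$, compactly supported in the $j$-th chart, that vanishes on $Y_j$ and is positive on $\Sigma_j\setminus\overline{N'}$. Choose a smooth $\chi\ge0$ vanishing exactly on $\Sigma$. Set
$$\theta=\chi\omega_0+\sum_j\chi_j\theta_j .$$
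On $\Sigma_j$ we have $\theta=\chi_j\theta_j$.

(a) Take an open set $U\supset\overline{N'}$ on which $\sigma$ is strictly plurisubharmonic. Choose smooth $\tilde\chi_j\ge0$, compactly supported in the $j$-th chart minus $Y_j$, and equal to $1$ on the compact set $\Sigma_j\setminus U$. Put
$$\phi_1=-\sigma+R\sum_j\tilde\chi_j(\rho_j-1),\qquad R>0.$$
Suppose $\xi\ne0$ is a vector at $x$ with $\theta[\xi]=0$. If $x\in\overline{N'}$, then $dd^c\phi_1[\xi]=-dd^c\sigma[\xi]<0$. Otherwise $x$ lies on exactly one $\Sigma_j$, and $\theta_j[\xi]=0$. By (5.2),
$$dd^c\phi_1[\xi]=-dd^c\sigma[\xi]-R\tilde\chi_j(x)|\xi|^2 .$$
This is negative for $x\in U$. It is also negative for $x\notin U$ once $R$ is large.

So $dd^c\phi_1$ is negative on $\ker\theta$. By compactness of the unit sphere bundle, $\theta-\varepsilon\,dd^c\phi_1>0$ for small $\varepsilon>0$. Take $\phi=\varepsilon\phi_1$.

(b) Suppose a maximum point $x\in Q_j\subset K_i$ is not interior to $K_i$. By Lemma 5.2(a) and (c), $x\notin\Psi_j(\partial\Delta)$, and hence $x\in\Sigma_j$. Thus $v$ has a local maximum at $x$ on $\{\rho_j\le1\}$, and $d\rho_j(x)\ne0$.

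By the Lagrange conditions, there is $s\ge0$ with $dv=s\,d\rho_j$ at $x$, and the real Hessian of $v-s\rho_j$ is nonpositive on $\ker d\rho_j$. Take $\xi\ne0$ with $\theta_j[\xi]=0$. By (5.2), its complex line lies in $\ker d\rho_j$, so
$$dd^cv[\xi]\le s\,dd^c\rho_j[\xi]\le0.$$
Since $\theta[\xi]=0$, this contradicts $\theta+dd^cv>0$. ∎

### Proof of Theorem B(2)

Take $\theta,\phi,\omega$ from Lemma 5.3. Choose smooth functions $\beta_i$ equal to $1$ near $K_i$ and to $0$ near every other $K_l$. The compact set $Y=\bigcup_i\operatorname{supp}d\beta_i$ misses $\bigcup_iK_i$, so $\theta>0$ on $Y$. Choose a smooth $g:X\to[\frac12,1]$ with $g=1$ on $\bigcup_iK_i$ and $g=\frac12$ on $Y$. Define
$$\mu=f\omega^n:=g\,\theta^n .$$
Then $f$ is smooth and positive outside $\Sigma$. For all small $t\in\mathbb R^q$,
$$v_t=\phi+\sum_it_i\beta_i\in\mathcal S^+.$$

*Each $K_i$ is critical.* Suppose not. We can approximate $1_{K_i}f$ in $L^p$ by smooth functions $f'>0$ with $f'\ge f$ on $K_i$. By Lemma 4.1, some such $f'$ admits $\psi'\in\mathcal P$ with $\omega_{\psi'}^n\ge\lambda'f'\omega^n$ and $\lambda'>1$.

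Let $u$ be the smooth solution of $\omega_u^n=cf'\omega^n$ given by (T1). By (T4), $c\ge\lambda'>1$. Since $\theta+dd^c(u-\phi)=\omega_u>0$, Lemma 5.3(b) shows that $u-\phi$ has a local maximum at an interior point of $K_i$. At that point $0<\omega_u\le\theta$. Hence $cf'\le f\le f'$ there, a contradiction.

*Solutions exist.* By (T1), solve $\omega_{u_0}^n=c\mu$. Criticality of $K_1$ gives $c\le1$. Comparison with $\phi\in\mathcal S^+$ in (T4) gives $c\ge1$. So $u_0\in\mathcal S$.

*The dimension.* Choose a minimal critical set $A_i\subset K_i$ for $i=1,\dots,q$, and extend these to a maximal family as in Section 4. Then $\ell_i(v_t)=\ell_i(\phi)+t_i$ for $i\le q$. By (4.2), every $\ell(v_t)$ with $t$ small lies in $\ell(\mathcal S)$. So the convex set $\ell(\mathcal S)$ has dimension at least $q$, and $\mathcal S/\mathbb R$ has dimension at least $q-1$. ∎

## References

Section numbers for [GL], [LP] and [LPT] refer to the arXiv versions.

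[AG] M. Akian, S. Gaubert, *Spectral theorem for convex monotone homogeneous maps, and ergodic control*, Nonlinear Anal. 52 (2003).

[BLZ] P. Badiane, C. H. Lu, A. Zeriahi, *Complex Monge–Ampère equations on Hermitian manifolds: from bounded to smooth solutions*, arXiv:2610.06473.

[Bł] Z. Błocki, *Uniqueness and stability for the complex Monge–Ampère equation on compact Kähler manifolds*, Indiana Univ. Math. J. 52 (2003).

[Bu] N. Buchdahl, *On compact Kähler surfaces*, Ann. Inst. Fourier 49 (1999).

[Di] S. Dinew, *Uniqueness and stability in $\mathcal E(X,\omega)$*, arXiv:0804.3407.

[DK] S. Dinew, S. Kołodziej, *Pluripotential estimates on compact Hermitian manifolds*, arXiv:0910.3937.

[Ga] P. Gauduchon, *Le théorème de l'excentricité nulle*, C. R. Acad. Sci. Paris 285 (1977).

[GL] V. Guedj, C. H. Lu, *Quasi-plurisubharmonic envelopes 3: Solving Monge–Ampère equations on hermitian manifolds*, J. Reine Angew. Math. 800 (2023); arXiv:2107.01938.

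[GPS] B. Guo, D. H. Phong, J. Sturm, *Green's functions and complex Monge–Ampère equations*, J. Differential Geom. 127 (2024).

[Ko] S. Kołodziej, *The Monge–Ampère equation on compact Kähler manifolds*, Indiana Univ. Math. J. 52 (2003).

[KN1] S. Kołodziej, N. C. Nguyen, *Weak solutions to the complex Monge–Ampère equation on Hermitian manifolds*, Contemp. Math. 644 (2015).

[KN2] S. Kołodziej, N. C. Nguyen, *Stability and regularity of solutions of the Monge–Ampère equation on Hermitian manifolds*, Adv. Math. 346 (2019); arXiv:1501.05749.

[Li] X. Li, *Monge–Ampère type equations on compact Hermitian manifolds with bounded mass property*, arXiv:2601.13446.

[LWZ] Y. Li, Z. Wang, X. Zhou, *Degenerate complex Monge–Ampère type equations on compact Hermitian manifolds and applications*, arXiv:2305.17955.

[LP] C. H. Lu, T.-T. Phung, *On uniqueness of solutions to complex Monge–Ampère mean field equations*, arXiv:2501.18281.

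[LPT] C. H. Lu, T.-T. Phung, T.-D. Tô, *Stability and Hölder regularity of solutions to complex Monge–Ampère equations on compact Hermitian manifolds*, Ann. Inst. Fourier 71 (2021); arXiv:2003.08417.

[Ng] N. C. Nguyen, *The complex Monge–Ampère type equation on compact Hermitian manifolds and applications*, Adv. Math. 286 (2016); arXiv:1501.00891.

[Nie] X. Nie, *Regularity of a complex Monge–Ampère equation on Hermitian manifolds*, Comm. Anal. Geom. 22 (2014).

[TW] V. Tosatti, B. Weinkove, *The complex Monge–Ampère equation on compact Hermitian manifolds*, J. Amer. Math. Soc. 23 (2010).
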